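# Secants of the universal scroll and unirational parametrizations of coprime degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth complex cubic hypersurface of dimension at least three has a unirational parametrization of odd degree if and only if it has an integral decomposition of the diagonal. This determines the cubic threefolds with parametrizations of coprime degrees, and shows that they are dense in moduli. We also prove that every retract rational variety has parametrizations of coprime degrees, and construct a retract rational complex sixfold that is not stably rational.

## 1. Introduction

We work over $\mathbb C$. For an $n$-dimensional variety $X$, let $u(X)$ be the greatest common divisor of the degrees of all dominant rational maps $\mathbb P^n\dashrightarrow X$, with $u(X)=0$ if there are none. We say that $X$ has *parametrizations of coprime degrees* if $u(X)=1$.

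A smooth projective $X$ has a *decomposition of the diagonal* if
$$\Delta=[X\times x_0]+Z\quad\text{in }CH_n(X\times X),$$
with $Z$ supported on $D\times X$ for a proper closed subset $D\subset X$. This is equivalent to universal $CH_0$-triviality, and it holds if $u(X)=1$ [V2, §1].

A smooth cubic of dimension $n\ge3$ has a parametrization of degree two [CG, Appendix B]. For cubics, $u(X)=1$ therefore means that some parametrization has odd degree.

### Previous results

Whether any smooth cubic threefold has $u(X)=1$ was a long-standing problem (see [CT, Remark 3.9]). Yang, Yu and Zhu [YYZ] found a two-dimensional family of examples. They asked whether there are others, whether $u(X)=1$ implies stable rationality, and whether the condition specializes in smooth families [YYZ, Questions 1.3–1.5]. Voisin had also raised the second question [V2, §1].

Voisin proved that a cubic threefold has a decomposition of the diagonal exactly when the class $\theta^4/4!$ on its intermediate Jacobian is algebraic. She showed that this happens on subvarieties of codimension at most three in moduli [V2]. It fails for the very general cubic threefold, by Engel, de Gaay Fortman and Schreieder [EGS]. Tschinkel and Zhang [TZ] constructed stably rational smooth cubics in every dimension $n\geq3$; their construction does not give density in moduli.

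For fourfolds, Hassett [Ha] asked whether all special cubics of discriminant $d\equiv2\pmod4$ have odd-degree parametrizations. This was known for general members when $d=14,18,26,30,38$ [Ha, Nu] and $d=42$ [La]. Russo and Staglianò later proved rationality for $d=26,38,42$ [RS].

### New results

**Theorem A.** *A smooth cubic hypersurface $X\subset\mathbb P^{n+1}$, $n\ge3$, has a unirational parametrization of odd degree if and only if it has a decomposition of the diagonal.*

**Corollary.**

1. *A smooth cubic threefold has parametrizations of coprime degrees if and only if $\theta^4/4!$ is algebraic on its intermediate Jacobian. Every nonempty Euclidean open subset of the moduli space contains a seven-dimensional family of such threefolds.*
2. *Every special cubic fourfold of discriminant $d\equiv2\pmod4$ has a parametrization of odd degree.*
3. *In a smooth family of cubics of dimension $n\geq3$ over an irreducible base, if the very general fibre has a parametrization of odd degree, then every fibre does.*

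The proof uses a general result that also settles the relation between coprime degrees and stable rationality. Recall that $X$ is *retract rational* if the identity of some dense open subset factors through an open subset of an affine space. Stably rational varieties are retract rational.

**Theorem B.** *The integer $u(X)$ is a stable birational invariant. If $X$ is retract rational, then $u(X)=1$.*

**Theorem C.** *Let $f\in k=\mathbb C(x,y)$ be the quotient of two very general polynomials of degree four, and let $k'=k[w]/(w^5-w-f)$. The complex sixfold with coordinates $x,y,t_0,\dots,t_4$ and equation*
$$N_{k'/k}(t_0+t_1w+\dots+t_4w^4)=1$$
*is retract rational but not stably rational. In particular, parametrizations of coprime degrees do not imply stable rationality.*

To my knowledge, retract rationality had been separated from stable rationality only over non-closed fields; see the introduction of [LS]. A smooth projective model of this sixfold also answers the question in [Sc, §11] of whether a rationally connected variety with a decomposition of the diagonal can be stably irrational.

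We do not bound the odd degree in Theorem A, and we do not decide whether these cubics are stably rational.

### Method

Lai [La], following Hassett and Tschinkel [HT], constructs a rational scroll $S$ in a cubic fourfold. He then parametrizes the fourfold by $\operatorname{Sym}^2S$, sending two points to the third point on their secant line.

We apply this construction to the *universal* scroll, the family $L$ of all lines on $X$. Although $L$ need not be rational, its secant map factors through a rational variety (§3). By §2, it then suffices to find an $n$-dimensional subvariety of $L$ or $\operatorname{Sym}^2L$, rational or not, of odd degree over $X$. In §§4–5 we obtain one from the decomposition of the diagonal. The example in Theorem C comes from a separate degeneration argument (§7).

## 2. Removing the rationality requirement

Call a variety a *tower* if it is obtained from $\mathbb P^N$ by successive blow-ups along smooth irreducible centres of codimension at least two. Part (a) below is a version, for finite sets, of an observation of Gromov; see [BB].

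**Proposition 2.1.** *Let $P$ be a tower of dimension $N\geq1$, and let $S\subset P$ be a finite set of closed points.*

*(a) Some open neighbourhood of $S$ is isomorphic to an open subset of $\mathbb A^N$.*

*(b) The rational prime divisors disjoint from $S$ generate $\operatorname{Pic}P$.*

*Proof.* For $\mathbb P^N$, use a hyperplane avoiding $S$. Suppose the statement holds for $P$. Let $b:P'\to P$ blow up a centre $Z$ of codimension $c$, with exceptional divisor $E$, and let $S'\subset P'$ be finite. Enlarge $S'$ so that it meets $E$, and put $S=b(S')$. Choose a neighbourhood $U\subset\mathbb A^N$ of $S$ as in (a). Let $\bar Z$ be the closure of $Z\cap U$ in $\mathbb A^N$.

Put $m=N-c+1$. A point $s'\in E$ over $s\in S$ corresponds to an $m$-dimensional subspace $T_{s'}\subset T_sP$ containing $T_sZ$. Let $q:\mathbb A^N\to\mathbb A^m$ be a general linear projection, with kernel $\Lambda$. Since $\dim\Lambda+\dim Z=N-1$, we have:

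- $q|_{\bar Z}$ is finite;
- $(s+\Lambda)\cap\bar Z\subset\{s\}$ for every $s\in S$;
- $\Lambda\cap T_{s'}=0$ for every $s'\in S'\cap E$.

Each fibre of $q|_{\bar Z}$ over $q(S)$ is thus empty or a reduced point. By Nakayama's lemma, $q|_{\bar Z}$ is a closed immersion over an affine open neighbourhood $V$ of $q(S)$.

Let $g$ be a reduced equation of the hypersurface $q(\bar Z)$. In coordinates $(x,y)$ on $V\times\mathbb A^{c-1}$, the variety $\bar Z$ is given by $g(x)=0$ and $y=r(x)$, with $r$ regular on $V$. After replacing $y$ by $y-r(x)$, its ideal is $(g,y_1,\dots,y_{c-1})$.

The chart of the blow-up where $g$ generates this ideal is $V\times\mathbb A^{c-1}$, with coordinates $x$ and $w_i=y_i/g$. It contains $S'$: we have $g\ne0$ on $S'\setminus E$, and $dg|_{T_{s'}}\ne0$ for $s'\in S'\cap E$. Restricting the chart to the part over $U$ proves (a).

For general $\lambda\in\mathbb C$, the closure $D'$ of $\{w_1=\lambda\}$ is a rational prime divisor disjoint from $S'$. Its image $D$ has local equation $y_1-\lambda g$, so has multiplicity one along $Z$. Hence
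$$[D']=b^*[D]-[E].$$
A rational prime divisor of $P$ disjoint from $S$ does not contain $Z$. Its pullback is therefore a rational prime divisor disjoint from $S'$. These pullbacks, together with $D'$, generate $\operatorname{Pic}P'$. ∎

Let $X$ be a projective variety and $K\supset\mathbb C$ a field. Call $x\in X(K)$ *liftable* if $\operatorname{Spec}K\to X$ factors through a $\mathbb C$-morphism $A\to X$, with $A$ open in some $\mathbb A^N_{\mathbb C}$. Call a morphism of varieties $W\to X$ liftable if the induced point of $X(\mathbb C(W))$ is liftable. Every morphism from a rational variety is liftable.

**Lemma 2.2.** *If $W$ is smooth and $g:W\to X$ is liftable, then $g(w)$ is liftable for every field $K$ and every $w\in W(K)$.*

*Proof.* We may assume that $w$ is a scheme point and $K=\kappa(w)$. Choose $A\to X$ through which the generic point factors. Resolve it to a morphism $P\to X$, where $P$ is a tower containing $A$.

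The regular local ring $\mathcal O_{W,w}$ is dominated by a valuation ring of $\mathbb C(W)$ with residue field $K$: compose the discrete valuations given by a regular system of parameters. By properness, the $\mathbb C(W)$-point of $P$ specializes to a $K$-point over $g(w)$. Apply Proposition 2.1(a) to a closed point in the closure of its image. ∎

We assign degree zero to a non-dominant map between varieties of the same dimension.

**Proposition 2.3.** *If $g:Y\to X$ is liftable and $\dim Y=\dim X=n$, then $u(X)$ divides $\deg g$.*

*Proof.* Choose a hypersurface $Y'\subset\mathbb A^{n+1}$ birational to $Y$, and a factorization
$$\operatorname{Spec}\mathbb C(Y')\to A\to X,\qquad A\subset\mathbb A^N.$$
Lift the $N$ coordinates of the first map to the local ring of $\mathbb A^{n+1}$ along $Y'$. This gives a rational map $\mathbb P^{n+1}\dashrightarrow X$ that is defined at the generic point of $Y'$ and restricts there to $g$. Resolve it to a morphism $f:P\to X$ from a tower.

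The homomorphism
$$f_*:\operatorname{Pic}P=CH_n(P)\longrightarrow CH_n(X)=\mathbb Z$$
sends the strict transform of $Y'$ to $\deg g$. It sends each rational prime divisor to a multiple of $u(X)$. Proposition 2.1(b) finishes the proof. ∎

*Proof of Theorem B.* We may take $X$ projective. If $X$ is retract rational, its identity map is liftable, so $u(X)=1$.

Clearly $u(X\times\mathbb P^r)$ divides $u(X)$. Conversely, let $A\to X\times\mathbb P^r$ be dominant of degree $d$, with $A$ open in $\mathbb A^{n+r}$. For general $t\in\mathbb P^r$, consider the components of the preimage of $X\times t$ that dominate $X$. Their maps to $X$ are liftable, and their degrees sum to $d$. Hence $u(X)$ divides $d$. ∎

## 3. The universal scroll and its secants

In §§3–5, let $X=\{C=0\}\subset\mathbb P^{n+1}$ be a smooth cubic with $n\ge3$, and let $h$ be its hyperplane class. We use the following standard facts [Hu, Chapter 2]. The Fano scheme $F$ of lines is smooth and irreducible of dimension $2n-4$. Its class in the Grassmannian is $18\sigma_{3,1}+27\sigma_{2,2}$. If $\psi:L\to F$ is the universal line, the evaluation map $p:L\to X$ is surjective.

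**Lemma 3.1.** *The map $p:L\to X$ is liftable.*

*Proof.* Let $l_1,l_2$ be the equations of two general tangent hyperplanes. Each cuts out a cubic with one ordinary double point, which is rational by projection from that point. The tangent hyperplanes form an irreducible family spanning the dual space. We may therefore assume that $l_1,l_2$ are independent on some line of $X$.

Consider the rational affine varieties
$$A_1=\{C=l_1=0,\ l_2=1\},\qquad A_2=\{C=l_2=0,\ l_1=1\}.$$
Write $C$ also for the associated symmetric trilinear form. For $(y,y')\in A_1\times A_2$, put $\alpha=C(y,y,y')$ and $\beta=C(y,y',y')$.

In the Grassmannian chart of lines disjoint from $\{l_1=l_2=0\}$, the equations
$$C(y)=C(y')=\alpha=\beta=0$$
define a nonempty open subscheme $F^\circ\subset F$. Their four differentials are independent along $F^\circ$. Thus $F^\circ$ is smooth of codimension two in the smooth locus of $A_1\times A_2$. The blow-up of this smooth locus along $F^\circ$ is the smooth rational variety
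$$W=\{(y,y',[s:t]):s\alpha+t\beta=0\}.$$

Since $C(sy+ty')=3st(s\alpha+t\beta)$, the formula $[sy+ty']$ defines a morphism $W\to X$. On the exceptional divisor, it is the map $p:L|_{F^\circ}\to X$. Apply Lemma 2.2. ∎

Let $U\subset X\times X$ be the open set of pairs of distinct points whose line is not contained in $X$. Write $\iota$ for the exchange of factors, and put
$$B=U/\iota,\qquad U_L=(p\times p)^{-1}(U),\qquad B_L=U_L/\iota.$$
Both quotients are smooth, and the induced map $p_B:B_L\to B$ is proper. The third point on a secant line defines a morphism $\phi:B\to X$.

**Lemma 3.2.** *The secant map $\phi p_B:B_L\to X$ is liftable.*

*Proof.* By Lemma 3.1, on a dense open subset $p$ factors through some $f:A\to X$, with $A\subset\mathbb A^N$ open. Then $\phi p_B$ factors generically through $(f\times f)^{-1}(U)/\iota$. This variety is smooth. It is also rational, being open in
$$\operatorname{Sym}^2\mathbb A^N\cong\mathbb A^N\times(\mathbb A^N/\pm1).$$
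Apply Lemma 2.2. ∎

By Lemma 2.2 and Proposition 2.3, $u(X)$ divides the degree over $X$ of every $n$-dimensional subvariety of $L$ or $B_L$. Theorem A is therefore reduced to the following statement.

**Proposition 3.3.** *If $X$ has a decomposition of the diagonal, then $L$ or $B_L$ contains an $n$-dimensional subvariety of odd degree over $X$.*

## 4. Cycles on the universal scroll modulo two

We first derive two relations on $\mathcal H=X^{[2]}$. The underlying geometry was used by Galkin and Shinder [GS] and by Voisin [V2].

Let $\varpi:\mathbb P(\mathcal S)\to\mathcal H$ be the family of lines spanned by length-two subschemes. Let $e:\mathbb P(\mathcal S)\to\mathbb P^{n+1}$ be the evaluation map. Put $H=e^*c_1(\mathcal O(1))$ and $\sigma_1=c_1(\mathcal S^\vee)$, so that $K_\varpi=-2H+\varpi^*\sigma_1$.

The universal subscheme $\Xi\subset\mathbb P(\mathcal S)$ is the blow-up of $X\times X$ along the diagonal. Denote its exceptional divisor by $E$, its first projection by $q=e|_\Xi$, and its double cover of $\mathcal H$ by $\pi$. Define $\delta\in\operatorname{Pic}\mathcal H$ by
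$$\pi_*\mathcal O_\Xi=\mathcal O\oplus\mathcal O(-\delta).$$
Then $\pi^*\delta=[E]$. Pushing forward the ideal sequence of $\Xi$ gives $R^1\varpi_*\mathcal O(-\Xi)=\mathcal O(-\delta)$, so
$$[\Xi]=2H+\varpi^*(\delta-\sigma_1).$$

Write $e^{-1}(X)=\Xi+R$. The residual divisor $R$ is cut out by a linear form on the fibres of $\varpi$. The two coefficients of this form define the scheme $\Pi\subset\mathcal H$ of subschemes spanning a line in $X$. This is a $\mathbb P^2$-bundle over $F$, hence smooth of codimension two. Thus $\rho:R\to\mathcal H$ is the blow-up along $\Pi$. Its exceptional divisor $\mathcal E$ maps to $X$ through $p:L\to X$.

Since $[R]=3H-[\Xi]$, adjunction gives
$$[\mathcal E]=K_{R/\mathcal H}=2\rho^*\sigma_1-\rho^*\delta-H|_R.$$
Define
$$\Phi=(e|_R)_*\rho^*:CH_k(\mathcal H)\to CH_k(X).$$
For every class $\beta$, the preceding formula yields
$$\Phi(\delta\cdot\beta)+h\cdot\Phi(\beta)\in 2CH_*(X)+p_*CH_*(L).\tag{1}$$
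Next, intersect $e_*\varpi^*\beta\in CH_{k+1}(\mathbb P^{n+1})$ with $X$. Using $e^{-1}(X)=\Xi+R$, we obtain
$$q_*\pi^*\beta+\Phi(\beta)\in\mathbb Z h^{n-k}\qquad(\beta\in CH_k(\mathcal H),\ k\le n).\tag{2}$$
Both relations remain valid after any field extension.

The next lemma is a version modulo two, for cycles of all intermediate dimensions, of Shen's universal generation theorem for one-cycles [Sh]. Related secant relations appear in [Mb].

**Lemma 4.1.** *For every field $K\supset\mathbb C$ and $1\le k\le n-1$,*
$$CH_k(X_K)=2CH_k(X_K)+p_*CH_k(L_K).$$

*Proof.* By the projection formula, $I=2CH_*(X_K)+p_*CH_*(L_K)$ is an ideal. We first show that $h\in I$.

For a complex line $\ell\subset X$, put $\tau=\psi_*p^*[\ell]$. Numerically $3\tau=\psi_*p^*h^{n-1}=\sigma_{n-2}|_F$. The divisor class $p_*\psi^*\tau$ therefore has degree
$$\int_F\tau^2=\frac19\int\sigma_{n-2}^2(18\sigma_{3,1}+27\sigma_{2,2})=5$$
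on $\ell$. As $\operatorname{Pic}X=\mathbb Zh$, this class is $5h$. Hence $h\in I$.

Now let $Z\subset X_K$ be integral of dimension $k$. Let $\widetilde Z\subset\Xi_K$ be the strict transform of $Z\times_KZ$. Its cycle is symmetric and has no component in $E$, so it equals $\pi^*\zeta$ for a $2k$-cycle $\zeta$ on $\mathcal H_K$. Put $\beta=\delta^k\cdot\zeta$. Then
$$q_*\pi^*\beta=q_*(E^k\cdot[\widetilde Z])=(-1)^{k-1}[Z].$$
Indeed, this class is supported on $Z$, so its coefficient can be computed over the smooth locus of $Z$. There $E\cap\widetilde Z=\mathbb P(T_Z)$, and $E$ restricts to $\mathcal O(-1)$.

Since $k\ge1$, relation (1) gives $\Phi(\beta)\in I$. Since $k<n$, relation (2) then gives $[Z]\in I$. ∎

**Lemma 4.2.** *If $X$ has a decomposition of the diagonal, then for some $a\in\mathbb Z$ and $\gamma\in CH_n(X\times L)$,*
$$\Delta=a[x_0\times X]+(1\times p)_*\gamma\quad\text{in }CH_n(X\times X)/2.\tag{3}$$

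*Proof.* Work modulo $2$ and the image of $(1\times p)_*$. The class $[X\times x_0]$ vanishes, because $p$ is surjective. So $\Delta$ is represented by a cycle none of whose components dominates the first factor.

Let $W$ be such a component, with first projection $T$. If $\dim T>0$, its generic fibre is a cycle on $X_{\mathbb C(T)}$ of dimension between $1$ and $n-1$. By Lemma 4.1 and localization, we can replace $W$ by a cycle supported over a proper closed subset of $T$.

Descending induction on $\dim T$ leaves only cycles $x\times X$. They are all rationally equivalent to $x_0\times X$, since $CH_0(X)=\mathbb Z$. ∎

## 5. The parity argument

We now prove Proposition 3.3. Assume that $X$ has a decomposition of the diagonal, and suppose for contradiction that

$(\ast)$ *every $n$-dimensional subvariety of $L$ or $B_L$ has even degree over $X$.*

Pushing (3) forward to the second factor shows that $a$ is odd. Thus
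$$\Delta-[x_0\times X]=(1\times p)_*\gamma\quad\text{in }CH_n(X\times X)/2.\tag{4}$$
We will construct a quadratic invariant that distinguishes the two sides.

### Step 1. The secant degree modulo two

For an $n$-dimensional subvariety $Y\subset B$, put $\lambda[Y]=\deg(\phi|_Y)\bmod2$.

**Lemma 5.1.** *Under $(\ast)$, this defines a homomorphism $\lambda:CH_n(B)\to\mathbb Z/2$. It vanishes on $\delta\cdot CH_{n+1}(B)$ and on $p_{B*}CH_n(B_L)$.*

*Proof.* We have $B=\mathcal H\setminus(\Pi\cup\pi(E))$. Consider $\Phi:CH_n(\mathcal H)\to CH_n(X)=\mathbb Z$.

By $(\ast)$, every $n$-cycle on $\mathcal E$ has even degree over $X$. It follows that $\Phi[\bar Y]\equiv\lambda[Y]\pmod2$, and that $\Phi$ is even on cycles supported on $\Pi$. By (1), and because $CH_{n+1}(X)=0$, it is also even on $\delta\cdot CH_{n+1}(\mathcal H)$.

Finally, $E$ maps isomorphically onto $\pi(E)$. The restriction $CH^*(\Xi)\to CH^*(E)$ is surjective by the projective bundle formula. Every class supported on $\pi(E)$ therefore has the form
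$$\pi_*(E\cdot\alpha)=\delta\cdot\pi_*\alpha,$$
and $\Phi$ is even on it.

By localization, $\Phi\bmod2$ descends to $CH_n(B)$, where it equals $\lambda$ and kills multiples of $\delta$. The vanishing on $p_{B*}CH_n(B_L)$ is part of $(\ast)$. ∎

### Step 2. Squaring a correspondence

We use a form of the squaring construction underlying Steenrod operations on Chow groups [Br]. Set
$$M=\big((X\times X)\times U\big)/\iota,$$
where $\iota$ sends $(s_1,s_2;x_1,x_2)$ to $(s_2,s_1;x_2,x_1)$. The action is free, so cycles on $M$ correspond bijectively to invariant cycles upstairs.

The locus $s_1=s_2$ gives a closed embedding $i:X\times B\hookrightarrow M$ of codimension $n$. Since $\iota$ acts by $-1$ on the normal bundle of the diagonal, the normal bundle of $i$ is $T_X\boxtimes\mathcal O_B(-\delta)$.

Let $\Gamma$ be an $n$-cycle on $X\times X$, with coordinates $(s,x)$. The restriction of $\Gamma\times\Gamma$ to the locus $(x_1,x_2)\in U$ is invariant. It descends to a $2n$-cycle $\Gamma^{(2)}$ on $M$. Define
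$$Q(\Gamma)=\operatorname{pr}_{B*}\,i^*\Gamma^{(2)}\in CH_n(B)/2.$$

**Lemma 5.2.** *The class $Q(\Gamma)$ depends only on the class of $\Gamma$ in $CH_n(X\times X)/2$. If $\Gamma=(1\times p)_*\gamma$, then $Q(\Gamma)$ lies in the image of $p_{B*}$.*

*Proof.* Replacing $\Gamma$ by $\Gamma+2\Gamma'$ changes $\Gamma\times\Gamma$ by twice an invariant cycle. This does not change $Q$.

Suppose $\Gamma_0$ and $\Gamma_\infty$ are rationally equivalent. They are the fibres at $0$ and $\infty$ of a cycle $\sum m_j[G_j]$ on $X\times X\times\mathbb P^1$, with each $G_j$ flat over $\mathbb P^1$. The invariant cycle
$$\sum_{j,k}m_jm_k[G_j\times_{\mathbb P^1}G_k]$$
has fibres $\Gamma_0\times\Gamma_0$ and $\Gamma_\infty\times\Gamma_\infty$. Restricting and descending it gives a rational equivalence between $\Gamma_0^{(2)}$ and $\Gamma_\infty^{(2)}$.

For the last assertion, put $M_L=((X\times X)\times U_L)/\iota$. The cycle $\gamma\times\gamma$ descends to a cycle on $M_L$ whose proper pushforward to $M$ is $\Gamma^{(2)}$. The inverse image of $X\times B$ in $M_L$ is $X\times B_L$. The assertion follows because refined Gysin maps commute with proper pushforward [Fu, Theorem 6.2]. ∎

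### Step 3. Evaluation

By (4) and Lemmas 5.1 and 5.2,
$$\lambda Q(\Delta-[x_0\times X])=0.\tag{5}$$
We now compute the left side directly. The square has three contributions.

- The term $\Delta\times\Delta$ is given by $s_1=x_1$ and $s_2=x_2$. It misses the locus $s_1=s_2$, because $x_1\ne x_2$ on $U$. It contributes zero.
- The square of $x_0\times X$ descends to $i_*[x_0\times B]$. By the self-intersection formula, it contributes $(-\delta)^n$.
- The two mixed terms are disjoint over $U$ and are exchanged by $\iota$. One of them is $\{s_1=x_0,\ s_2=x_2\}$, which meets $s_1=s_2$ transversally along $x_2=x_0$. Together they contribute $-[X_0]$, where $X_0\subset B$ consists of the pairs containing $x_0$.

Consequently
$$Q(\Delta-[x_0\times X])=\delta^n+[X_0]\quad\text{in }CH_n(B)/2.$$
Lemma 5.1 gives $\lambda(\delta^n)=0$. On $X_0$, the map $\phi$ is the birational involution of $X$ defined by projection from $x_0$. Hence $\lambda[X_0]=1$, contradicting (5). This proves Proposition 3.3. ∎

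*Proof of Theorem A.* If $X$ has a decomposition of the diagonal, Proposition 3.3 and the reduction in §3 show that $u(X)$ is odd. Some parametrization therefore has odd degree. Conversely, an odd-degree parametrization, together with the one of degree two, gives $u(X)=1$ and hence a decomposition of the diagonal. ∎

## 6. Proof of the Corollary

Every special cubic fourfold of discriminant $d\equiv2\pmod4$ has a decomposition of the diagonal [V2, Theorem 5.6]. Having such a decomposition specializes in smooth projective families [V1, Theorem 2.1]. Theorem A thus gives (2) and (3). The equivalence in (1) follows from Theorem A and Voisin's criterion recalled in §1.

It remains to prove density. We use Voisin's construction by odd-degree isogenies from Jacobians [V2].

Fix a smooth cubic threefold with period point $\tau$ in the Siegel space $\mathbb H_5$, which has dimension $15$. By infinitesimal Torelli, its small deformations give a ten-dimensional submanifold $\mathcal M\subset\mathbb H_5$. Small deformations of a nonhyperelliptic curve of genus five give a twelve-dimensional submanifold $\mathcal J$. Choose $g\in Sp_{10}(\mathbb R)$ carrying the base point of $\mathcal J$ to $\tau$.

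The projectivized cotangent space at $\tau$ is the space of quadrics in five variables. The conormal space of $\mathcal M$ gives a $\mathbb P^4$ in it. The conormal space of $g\mathcal J$ gives the net of quadrics containing a canonical curve, all of which have rank at least three.

The $GL_5$-orbits of quadrics of ranks $3,4,5$ have dimensions $11,13,14$, each greater than $2+4$. By Kleiman's theorem, applied on each orbit, a general translate of the net misses the $\mathbb P^4$. The stabilizer $U(5)$ of $\tau$ is Zariski dense in $GL_5(\mathbb C)$. We may therefore choose $g$ so that $g\mathcal J$ meets $\mathcal M$ transversally at $\tau$.

The group $Sp_{10}(\mathbb Z_{(2)})$ is dense in $Sp_{10}(\mathbb R)$, since the latter is generated by root subgroups. For $g'\in Sp_{10}(\mathbb Z_{(2)})$ sufficiently close to $g$, the intersection $g'\mathcal J\cap\mathcal M$ contains a seven-dimensional submanifold as close to $\tau$ as we wish.

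Choose an odd integer $m$ with $mg'$ integral. For each cubic $X$ in this submanifold, $mg'$ defines an isogeny $\mu:J(\Gamma)\to J(X)$ from the Jacobian of a genus-five curve, and
$$\mu_*[\Gamma]=m^2\theta^4/4!.$$
The class $2\theta^4/4!$ is algebraic because $J(X)$ is a Prym variety. Hence $\theta^4/4!$ is algebraic. ∎

## 7. Proof of Theorem C

We use two published results.

**Norm-one tori.** If a degree-five field extension has Galois closure with group $S_5$, then its norm-one torus is retract rational but not stably rational over the ground field ([CTS], [LB]; see [En, §4]).

**Specialization of stable birational types** ([NS]; see [NO, §2]). Let $\mathcal V$ be a proper strictly toroidal model over the valuation ring of the complex Puiseux field. Suppose its generic fibre is smooth and stably rational, and its special fibre has two components $V_1,V_2$ with irreducible intersection $V_{12}$. Then
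$$[V_1]+[V_2]-[V_{12}]=[\mathrm{pt}]\tag{6}$$
in the free abelian group on stable birational classes of complex varieties. Moreover, in any smooth proper family in characteristic zero, the locus of stably rational geometric fibres is a countable union of closed subsets.

**The family.** The polynomial $w^5-w$ has simple critical points and distinct critical values. The extension of $\mathbb C(z)$ defined by $w^5-w=z$ therefore has Galois closure with group $S_5$. Let $T$ be its norm-one torus. Choose a smooth projective fivefold $Y$ with a morphism
$$(a_0:a_1):Y\to\mathbb P^1,\qquad z=a_1/a_0,$$
whose generic fibre is birational to $T$.

Consider the base-point-free linear system of hypersurfaces
$$V=\{A_0a_0+A_1a_1=0\}\subset\mathbb P^2\times Y,$$
where $A_0,A_1$ are ternary quartics. A general member is smooth. It is irreducible because its fibres over $Y$ are connected. Its generic fibre over $\mathbb P^2$ is birational to the base change of $T$ by $z=-A_0/A_1$. Thus a very general $V$ is birational to the sixfold of Theorem C.

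**Retract rationality.** The identity of a dense open subset of $T$ factors through an open subset of $\mathbb A^N_{\mathbb C(z)}$. Base change this factorization to $\mathbb C(\mathbb P^2)$, and spread it out over an open subset of $\mathbb A^2$. The identity of a dense open subset of $V$ then factors through an open subset of $\mathbb A^{N+2}_{\mathbb C}$. So $V$ is retract rational, and $u(V)=1$ by Theorem B.

**Stable irrationality.** Let $D=\{g=0\}\subset\mathbb P^2$ be a general plane cubic, mapping to $\mathbb P^1$ by $(x_0:x_1)$. Its branch locus is disjoint from that of the $S_5$-cover. The intersection of the two function fields is unramified over $\mathbb P^1$, so it equals $\mathbb C(z)$. The Galois group therefore remains $S_5$ over $\mathbb C(D)$. Hence
$$T_{\mathbb C(D)}\text{ is not stably rational over }\mathbb C(D).\tag{7}$$

For a general section $s=A_0a_0+A_1a_1$, consider the degeneration
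$$\mathcal V:\quad g\cdot(x_0a_1-x_1a_0)=ts$$
within our linear system. Its special fibre has components
$$V_1=D\times Y,\qquad V_2=\{x_0a_1=x_1a_0\}.$$
The second is a $\mathbb P^1$-bundle over $Y$. Their intersection $V_{12}=D\times_{\mathbb P^1}Y$ is smooth by Bertini. It is irreducible because $Y\to\mathbb P^1$ is flat with geometrically integral generic fibre.

By Bertini again, $V_1+V_2+\{s=0\}$ has simple normal crossings. The generic fibre of $\mathcal V$ is therefore smooth. Along the special fibre, the model is Zariski locally smooth over the base, over $\{y_1y_2=t\}$, or over $\{y_1y_2=ty_0\}$. It is thus strictly toroidal [NO, §2.2].

Suppose its generic fibre over the Puiseux field is stably rational. The variety $V_1$ is not stably rational, since it maps onto an elliptic curve. Equation (6) then forces
$$[V_2]=[\mathrm{pt}],\qquad [V_{12}]=[V_1].$$
So $Y$ is stably rational, and $V_{12}$ is stably birational to $D$. For some $r$ there is a birational map
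$$V_{12}\times\mathbb P^r\dashrightarrow D\times\mathbb P^{r+4}.$$

Both sides map to $D$ with rational general fibres. Every rational map from a rational variety to $D$ is constant, so the birational map and its inverse preserve these fibrations. After composing with an automorphism of $D$, we obtain a birational map over $D$. Its generic fibre makes $T_{\mathbb C(D)}$ stably rational, contradicting (7).

The linear system therefore has a smooth geometric member that is not stably rational. By the specialization theorem, its very general complex member is not stably rational. ∎

## References

[BB] F. Bogomolov, C. Böhning, *On uniformly rational varieties*, Amer. Math. Soc. Transl. Ser. 2, 234 (2014).

[Br] P. Brosnan, *Steenrod operations in Chow theory*, Trans. Amer. Math. Soc. 355 (2003).

[CG] C. H. Clemens, P. Griffiths, *The intermediate Jacobian of the cubic threefold*, Ann. of Math. 95 (1972).

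[CT] J.-L. Colliot-Thélène, *$CH_0$-trivialité universelle d'hypersurfaces cubiques presque diagonales*, Algebr. Geom. 4 (2017).

[CTS] J.-L. Colliot-Thélène, J.-J. Sansuc, *Principal homogeneous spaces under flasque tori: applications*, J. Algebra 106 (1987).

[EGS] P. Engel, O. de Gaay Fortman, S. Schreieder, *Matroids and the integral Hodge conjecture for abelian varieties*, arXiv:2507.15704.

[En] S. Endo, *The rationality problem for norm one tori*, Nagoya Math. J. 202 (2011).

[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[GS] S. Galkin, E. Shinder, *The Fano variety of lines and rationality problem for a cubic hypersurface*, arXiv:1405.5154.

[Ha] B. Hassett, *Cubic fourfolds, K3 surfaces, and rationality questions*, Lecture Notes in Math. 2172 (2016).

[HT] B. Hassett, Y. Tschinkel, *Rational curves on holomorphic symplectic fourfolds*, Geom. Funct. Anal. 11 (2001).

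[Hu] D. Huybrechts, *The Geometry of Cubic Hypersurfaces*, Cambridge University Press, 2023.

[La] K.-W. Lai, *New cubic fourfolds with odd-degree unirational parametrizations*, Algebra Number Theory 11 (2017).

[LB] L. Le Bruyn, *Generic norm one tori*, Nieuw Arch. Wisk. 13 (1995).

[LS] J. Lange, S. Schreieder, *On the rationality problem for low degree hypersurfaces*, arXiv:2409.12834.

[Mb] R. Mboro, *Remarks on the $CH_2$ of cubic hypersurfaces*, arXiv:1701.04488.

[NO] J. Nicaise, J. C. Ottem, *Tropical degenerations and stable rationality*, Duke Math. J. 171 (2022); arXiv:1911.06138.

[NS] J. Nicaise, E. Shinder, *The motivic nearby fiber and degeneration of stable rationality*, Invent. Math. 217 (2019).

[Nu] H. Nuer, *Unirationality of moduli spaces of special cubic fourfolds and K3 surfaces*, Lecture Notes in Math. 2172 (2016).

[RS] F. Russo, G. Staglianò, *Congruences of 5-secant conics and the rationality of some admissible cubic fourfolds*, Duke Math. J. 168 (2019); *Trisecant flops, their associated K3 surfaces and the rationality of some cubic fourfolds*, J. Eur. Math. Soc. 25 (2023).

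[Sc] S. Schreieder, *Unramified cohomology, algebraic cycles and rationality*, arXiv:2106.01057.

[Sh] M. Shen, *Rationality, universal generation and the integral Hodge conjecture*, arXiv:1602.07331.

[TZ] Y. Tschinkel, Z. Zhang, *Universal torsors over quartic del Pezzo surfaces and stable rationality*, arXiv:2608.20029.

[V1] C. Voisin, *Unirational threefolds with no universal codimension 2 cycle*, Invent. Math. 201 (2015).

[V2] C. Voisin, *On the universal $CH_0$ group of cubic hypersurfaces*, J. Eur. Math. Soc. 19 (2017).

[YYZ] S. Yang, X. Yu, Z. Zhu, *Nonrational varieties with unirational parametrizations of coprime degrees*, arXiv:2508.03623.
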